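# The number of 1-perfect binary codes: a larger lower bound and the asymptotics of the logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B(n-1)$ be the number of 1-perfect binary codes of length $n-1=2^m-1$. Krotov and Avgustinovich proved a lower bound on $B(n-1)$ and conjectured that it is asymptotically exact. We improve their bound by a factor $15-o(1)$, which disproves the conjecture. We also prove that the conjecture holds on the logarithmic scale: $\log_2B(n-1)\sim 2^{n/2}/n$. The best previous upper bound on $\log_2 B(n-1)$ had the form $2^{n-o(n)}$.

## 1. Introduction

Throughout, $n=2^m$, logarithms are binary, and asymptotic statements refer to $m\to\infty$. Put
$$\mu=2^{n/2}/n .$$

**Known lower bounds.** Vasil'ev's construction [9] gives $\log B(n-1)\ge\mu$. The lower-order terms were improved by Avgustinovich and Solov'eva [2], Malyugin [6] and Krotov [3]. The best bound known to us is due to Krotov and Avgustinovich [4]. Put
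$$t_k=\frac{2^k}{2k},\qquad D_k=2\left(\frac12\binom{n/k}{n/(2k)}\right)^{k},\qquad K(n)=\frac{n!}{6\,((n/4)!)^4}\prod_{k=4,8,\dots,n/2}D_k^{\,t_k}.$$
Theorems 1 and 2 of [4], where our $k$ is written $n/k$, give
$$B(n-1)\ge(1-o(1))K(n).$$
Conjecture 1 of [4] states that $B(n-1)\sim K(n)$. Note that $\log K(n)=\mu+O(2^{n/4})$.

**Known upper bound.** Avgustinovich [1] proved
$$\log B(n-1)\le 2^{\,n-\frac32\log n+\log\log(en)}.$$
Potapov's recent book [7, §1.4] records as a well-known problem the task of finding an upper bound on $B(n-1)$ smaller than $2^{2^{n-o(n)}}$.

**New results.**

**Theorem 1.** $B(n-1)\ge(15-o(1))\,K(n)$. In particular, the Krotov–Avgustinovich conjecture is false.

**Theorem 2.**
$$\log B(n-1)=\frac{2^{n/2}}{n}\left(1+O\!\left(\frac{\log^{21}n}{n}\right)\right).$$

The cube has only $2^{O(n\log n)}$ isometries, so Theorem 2 also holds for the number of inequivalent codes.

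The splitting operation in Section 3 is a reformulation of the local-automorphism construction of [4]. What is new there is a larger family of starting configurations, together with a uniqueness argument that applies to them. For Theorem 2 we reveal a code in a random order, as in Radhakrishnan's entropy method [8]. The use of random *lexicographic* orders comes from the work of Linial and Luria on Latin hypercubes [5]. The proofs below use no results from these papers.

## 2. Notation

Words of length $n$ are identified with subsets of $[n]$, and $+$ denotes symmetric difference. A *pair* is a 2-subset of $[n]$, and a *matching* is a set of disjoint pairs. For a word $x$ and a matching $I$, write
$$x_I=x+\sum_{e\in I}e .$$

From now on, a *code* is an extended 1-perfect code: a set $C$ of even-weight words such that every odd-weight word has exactly one neighbour in $C$. Equivalently, it is a set of $N=2^{n-1}/n$ even words with pairwise distances at least 4. Appending a parity bit shows that the number of codes is $B=B(n-1)$.

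A *non-codeword* is an even word outside $C$. For a non-codeword $z$, the set
$$M_z=\{e:\ |e|=2,\ z+e\in C\}$$
is a perfect matching of $[n]$, because each neighbour of $z$ has exactly one neighbour in $C$. Since no two codewords are at distance 2,
$$M_z\cap M_{z'}=\varnothing\quad\text{for non-codewords } z,z' \text{ at distance }2. \tag{1}$$
It follows that for every codeword $c$ and every matching $P$,
$$Q(c,P)=\{e:\ |e|=2,\ |M_{c+e}\cap P|>n/4\}\quad\text{is a matching.} \tag{2}$$

## 3. Proof of Theorem 1

Let $k\le n$ be a power of two. Partition $[n]$ into $k$ *blocks* of equal size and prescribe a parity for each block, with even sum. The set of all words having these parities is a *$k$-tile*. A tile determines its partition: two coordinates lie in the same block exactly when flipping both preserves the tile.

A *$k$-system* is a set of $t_k$ $k$-tiles with pairwise distances at least 4. Thus the $n$-systems are exactly the codes.

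### 3.1. Many 8-systems

A *bisection* of a set is an unordered partition into two equal halves. Put
$$\Pi=\frac{n!}{24\,((n/4)!)^4},\qquad s=\frac12\binom{n/4}{n/8}.$$
These count the partitions of $[n]$ into four equal quarters and the bisections of one quarter, respectively. Since $D_4=2s^4$ and $t_4=2$,
$$K(n)=16\,\Pi\, s^8\prod_{k=8,16,\dots,n/2}D_k^{\,t_k}. \tag{3}$$

**Lemma 3.** There are at least $240\,\Pi\,s^4(s-1)^4$ different 8-systems.

*Proof.* Choose the following data:

- a partition of $[n]$ into equal quarters $X_1,\dots,X_4$;
- for each $i$, an ordered pair $(\sigma_{i,0},\sigma_{i,1})$ of distinct bisections of $X_i$;
- an even coset $\mathcal H$ of an extended Hamming code of length 8.

There are $8!/1344=30$ extended Hamming codes of length 8, each with 8 even cosets. So there are 240 choices of $\mathcal H$. Order the quarters, and the two halves of each bisection, by their least elements.

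Define $\phi=(\phi_1,\dots,\phi_4):\mathbb F_2^n\to(\mathbb F_2^2)^4$ as follows. If $x$ has parity $p$ on $X_i$, then $\phi_i(x)$ lists the parities of $x$ on the two halves of $\sigma_{i,p}$.

Flipping a coordinate in $X_i$ changes the sum of the two bits of $\phi_i(x)$, so it changes exactly one of those bits. It does not affect the other $\phi_j$. Hence $\phi$ does not increase distances, and the 16 sets $\phi^{-1}(h)$, $h\in\mathcal H$, have pairwise distances at least 4.

Each of these sets is an 8-tile. Indeed, $\phi_i(x)=(\alpha,\beta)$ holds exactly when $x$ has parities $\alpha,\beta$ on the halves of $\sigma_{i,\alpha+\beta}$. So we have an 8-system.

It remains to recover the data from the system. The extended Hamming code of length 8 is self-dual with minimum weight 4, so no sum of two coordinates is constant on $\mathcal H$. Thus both bisections of each quarter occur in the system. Because they are distinct, the quarters are the connected components of the hypergraph formed by all blocks of all the tiles. Next, $\sigma_{i,p}$ can be read from any tile having parity $p$ on $X_i$. This determines $\phi$, and then $\mathcal H$. ∎

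### 3.2. Splitting

Let $8\le k\le n/2$ and let $\Theta$ be a $k$-tile. Bisect each of its blocks, call one half of each block the first half, and choose $\varepsilon\in\mathbb F_2$. Take all $2k$-tiles inside $\Theta$ that have the refined partition and whose parities on the first halves sum to $\varepsilon$. We call this set of $2^{k-1}$ tiles a *splitting*, with *parent* $\Theta$.

The tile $\Theta$ has exactly $D_k$ splittings. A splitting of a given parent is determined by any one of its members.

Let $G$ be the perfect matching on the $2k$ new blocks that joins the two halves of each old block. The parity vectors of the members of the splitting form a coset of the linear space
$$R_G=\{\text{unions of an even number of edges of }G\}.$$
This space has minimum weight 4. Since $2^{k-1}t_k=t_{2k}$, splitting every tile of a $k$-system gives a $2k$-system.

The edges of $G$ are the two-element intersections of weight-4 vectors of $R_G$. Hence a splitting determines $G$, and therefore its parent.

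**Lemma 4.** Split the tiles of a $k$-system $\mathcal S$ independently and uniformly at random, obtaining $\mathcal S'$. The probability that $\mathcal S'$ contains a splitting of some $k$-tile, other than the $t_k$ chosen splittings, is at most $2^{-7n+o(n)}$. This holds uniformly in $\mathcal S$ and in $8\le k\le n/2$.

*Proof.* Suppose two distinct splittings contained in $\mathcal S'$ share a member, with parity vector $h$. They then have the same partition and different matchings $G\ne G'$. Choose $f\in G$ and $f'\in G'$ with exactly one common end.

If some edge $e$ belonged to both $G$ and $G'$, the tiles with parity vectors $h+e+f$ and $h+e+f'$ would be at distance 2. So $G\cap G'=\varnothing$, and $G\cup G'$ consists of at most $k/2$ cycles. Every vector in $R_G\cap R_{G'}$ is a union of vertex sets of these cycles. The two splittings therefore share at most $2^{k/2}$ members.

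Consequently, the members of an additional splitting lie in at least $2^{k/2-1}$ different tiles of $\mathcal S$.

Fix one tile of $\mathcal S$ and condition on its splitting. At most $2^{k-1}(2k)^k$ candidate splittings share a member with it, since a member and a matching $G'$ specify a candidate. A candidate that could be an additional splitting prescribes the splittings of at least $2^{k/2-1}-1$ other tiles of $\mathcal S$. The probability in question is therefore at most
$$(8k)^k\,D_k^{-(2^{k/2-1}-1)}.$$

For $k\le\sqrt n$, we have $D_k\ge 2^n/(2n)^k=2^{n-o(n)}$ and $2^{k/2-1}-1\ge7$, which gives the bound. For $k>\sqrt n$, it suffices to use $D_k\ge2$. ∎

Now start from any 8-system and split repeatedly until an $n$-system is reached. There are $\prod_{k=8,16,\dots,n/2}D_k^{t_k}$ sequences of choices. By Lemma 4, a proportion $1-o(1)$ of them create no additional splitting at any step.

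For such a sequence, each system determines the previous one, as the set of parents of all splittings it contains. Different such sequences therefore give different codes, including sequences that start from different 8-systems. By Lemma 3 and (3),
$$B\ge(1-o(1))\,240\,\Pi\,s^4(s-1)^4\prod_{k=8,16,\dots,n/2}D_k^{\,t_k}=(15-o(1))K(n).$$
This proves Theorem 1. ∎

## 4. Proof of Theorem 2

Since $\log B\ge\mu$, only the upper bound is needed.

### 4.1. A first bound

For a uniformly random word $v'$, order the words $x$ by the lexicographic order of $x+v'$. For a pair $e$, whether $y$ precedes $y+e$ depends only on the bit of $v'$ at $\min e$. Hence, for disjoint pairs $e_1,\dots,e_r$,
$$\Pr(y\text{ precedes all of } y+e_1,\dots,y+e_r)=2^{-r}. \tag{4}$$

This already gives the correct exponent. Let $X$ be the set of non-codewords that precede all $n/2$ codewords at distance 2 from them. By (4), some choice of $v'$ gives $|X|\le2^{n/2-1}$. The code can be recovered from $v'$ and $X$: scan the even words in order, and accept a word unless it lies in $X$ or is at distance 2 from a word already accepted. Counting the possible $(v',X)$ gives
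$$\log B\le n+(n/2+2)\,2^{n/2-1}.$$
The rest of the proof removes the remaining factor of order $n^2$. We assume that $n$ is large.

### 4.2. Levels, frames and marks

Let $\ell=\lceil\log^2n\rceil$. An integer $L=O(\ell^4)$, depending only on $n$, will be fixed in Section 5.1. Put $L'=5L\ell$.

Fix a code $C$ and a word $v$. The *level* of a word $x$ is $|x+v|$. Let $\mathcal C_r$ be the set of codes that agree with $C$ on all levels below $r$.

An even word $y$ of level $r$ is *undecided* if it belongs to some, but not all, codes in $\mathcal C_r$. An undecided word $y$ is *regular* if $r\ge1$ and, for each $b\in y+v$, the word $y+\{b\}$ has exactly one undecided neighbour of level $r$ other than $y$. This neighbour is denoted $y^b$ and called a *partner* of $y$.

If $y$ is regular, every code in $\mathcal C_r$ contains exactly one of $y$ and $y^b$. To see this, note that some code in $\mathcal C_r$ contains $y$, and hence contains no other neighbour of $y+\{b\}$. A code in $\mathcal C_r$ that omits $y$ must therefore cover $y+\{b\}$ by an undecided word of level $r$, which is $y^b$.

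In particular, the $r$ partners of $y$ lie in a common code. They are distinct, since $b$ is the only element of $y+y^b$ in $y+v$. So the $r$ pairs $y+y^b$ are disjoint.

We need three further definitions.

- A *frame* at a codeword $c$ is a matching $P$ with $|P|\ge n/2-L$ such that $c_I\in C$ for all $I\subseteq P$ with $|I|\in\{2,4\}$.

- An even word $y$ is *marked* if there is a matching $P$, called a *witness*, such that:
  1. $|P|\ge n/2-L$;
  2. at least $\sqrt n$ pairs of $P$ are contained in $y+v$;
  3. $y_I\in C$ whenever $I\subseteq P$, $|I|\in\{2,4\}$, and $y_I$ has lower level than $y$.

- For a non-codeword $z$, call a matching $I$ *closed* if $\bigcup I$ is a union of pairs of $M_z$. We call $z$ a *hole* if there is a matching $P$ with $P\cap M_z=\varnothing$ and $|P|\ge n/2-L'$ such that $z_I\in C$ for every non-closed $I\subseteq P$ with $|I|\in\{2,4\}$.

Frames and holes depend only on $C$. Whether $y$ is undecided, regular or marked depends only on $v$ and on the part of $C$ below the level of $y$.

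Informally, almost every real choice in revealing a code is between two partners. A mark is evidence that a word is a codeword, and essentially only holes are marked wrongly. We shall show that holes are rare, and that on average at most about $\mu$ choices involve no mark.

For a non-codeword $z$, define a distribution $\mathbb P_z$ on $v$ as follows. Put $u=z+v$. Independently for each $\{a,b\}\in M_z$, let $u\cap\{a,b\}$ be $\varnothing$, $\{a\}$ or $\{b\}$ with probabilities $\frac12,\frac14,\frac14$.

A probability is *negligible* if it is $n^{-\omega(1)}$, uniformly in $C$ and $z$. The following three lemmas are proved in Section 5.

**Lemma 5.** Outside an event of negligible $\mathbb P_z$-probability, if $z$ is undecided, then $z$ is regular and $z+e$ has a frame for every $e\in M_z$ that meets $u$.

**Lemma 6.**

(a) If $z$ is not a hole, then $\mathbb P_z(z\text{ is marked})$ is negligible.

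(b) If $e\in M_z$ and $z+e$ has a frame $P$ with $|P\cap M_z|\le n/4$, then $\mathbb P_z(z+e\text{ is not marked})$ is negligible.

**Lemma 7.** Every code has $O(NL'^2/n)$ holes.

### 4.3. Predicting a code

Choose $v$ and $v'$ independently and uniformly. For each even $y\ne v$, choose $b(y)\in y+v$ uniformly and independently of $v'$. Scan the even words by increasing level, breaking ties by the lexicographic order of $x+v'$.

Call $y$ *free* if it belongs to some, but not all, of the codes that agree with $C$ on all earlier words. A free word is undecided. Using only the earlier words, assign probabilities to the alternatives $y\in C$ and $y\notin C$ by the following rules.

1. If $y$ is not free, give probability 1 to the forced alternative.
2. If $y$ is free and not regular, give probability $2^{-n}$ to $y\notin C$.
3. If $y$ is free and regular, *select* the couple $\{y,y^{b(y)}\}$. Exactly one of its words is a codeword.
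   - If at least one of them is marked, give probability $1-n^{-2}$ to the alternative that the earliest marked one is the codeword.
   - Otherwise give probability $1/2$ to each alternative.

Let $\pi(C)$ be the product of the probabilities given to the true alternatives. For each outcome of the random choices, $\sum_C\pi(C)\le1$. By Jensen's inequality, the average of $-\log\pi(C)$ over all codes is at least $\log B$. Hence
$$\log B\le\max_C\ \mathbb E[-\log\pi(C)]. \tag{5}$$

Fix $C$. The *cost* of a step is minus the logarithm of the probability it gives to the true alternative. Put $\theta=2^{-n/2}$, so that $\mu=2\theta N$ and $\theta2^n=n\mu$.

If a non-codeword $z$ is undecided, then $u=z+v$ contains no pair $e\in M_z$. Otherwise $z+e$ would be a codeword of lower level at distance 2 from $z$. For every $u$ containing no such pair,
$$2^{-n}\,2^{-|u|}=\theta\,\mathbb P_z(u). \tag{6}$$

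**Cost of rule 2.** We use $-\log(1-x)\le2x$ for $0\le x\le1/2$. The codewords handled by rule 2 cost at most 1 in total. Each non-codeword handled by it costs $n$.

A free non-codeword $z$ must precede the $|u|$ codewords $z+e$ on its own level. By (4), (6) and Lemma 5, the expected cost of rule 2 is at most
$$1+n\theta\sum_z\mathbb P_z(z\text{ is undecided and not regular})=O(\mu/n).$$

**Counting selections.** Every selected couple has the form $\{z,z+e\}$, where $z$ is an undecided non-codeword and $e\in M_z$ meets $u$.

A free regular word precedes all its partners. So, given $v$, each of the two words selects this couple with probability at most $2^{-|u|}/|u|$, by (4).

Let $\mathcal E(z,e)$ be any events depending only on $v$. By (6), the expected number of selections for which $\mathcal E(z,e)$ holds is at most
$$2\theta\sum_z\sum_{e\in M_z}\mathbb E_z\!\left[\frac{\mathbf 1\{e\cap u\ne\varnothing\}}{|u|}\,\mathbf 1\{z\text{ is undecided and }\mathcal E(z,e)\}\right]. \tag{7}$$
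The fraction is read as 0 when $u=\varnothing$. For fixed $z$, these fractions sum over $e$ to at most 1. By symmetry, each has expectation at most $2/n$.

**Correct predictions under rule 3.** By (7), the expected number of all selections is at most $2\theta\,2^{n-1}=n\mu$. A correct prediction from a mark costs at most $2n^{-2}$. These steps contribute $O(\mu/n)$.

**Wrong predictions under rule 3.** A wrong prediction costs $2\log n$ and requires the non-codeword $z$ to be marked. By (7) and Lemmas 6(a) and 7, the expected number of wrong predictions is at most
$$2\theta\sum_z\mathbb P_z(z\text{ is marked})=O(\mu L'^2/n).$$
Since $L'=O(\log^{10}n)$, they contribute $O(\mu\,n^{-1}\log^{21}n)$.

**Selections without a mark.** Each costs exactly 1. Call $(z,e)$ *plain* if the codeword $z+e$ has a frame, and every frame $P$ at $z+e$ satisfies $|P\cap M_z|>n/4$.

Apply (7) with $\mathcal E(z,e)$ the event that $z+e$ is not marked. If $(z,e)$ is not plain, the corresponding expectation is negligible, by Lemma 5 or Lemma 6(b). These terms contribute $O(\mu/n)$.

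If a codeword $c$ has a frame $P$, then every plain $(z,e)$ with $z+e=c$ has $e\in Q(c,P)$. By (2), there are at most $Nn/2$ plain $(z,e)$ in total. They contribute at most
$$2\theta\cdot\frac{Nn}{2}\cdot\frac2n=\mu .$$

Adding the contributions in (5) gives $\log B\le\mu+O(\mu\,n^{-1}\log^{21}n)$. This proves Theorem 2, given the three lemmas.

## 5. Proofs of Lemmas 5–7

In Sections 5.1 and 5.2, fix $C$ and $z$, write $M=M_z$ and $r=|u|$, and work under $\mathbb P_z$.

A *pattern* is an event that prescribes $u\cap g$ to be a given singleton for each of at most eight pairs $g\in M$. These pairs form its *support*. A pattern has probability at least $4^{-8}$, and patterns with disjoint supports are independent. So, among $t$ patterns with disjoint supports, at least one occurs except with probability $\exp(-\Omega(t))$. This is negligible for $t\ge\ell$.

### 5.1. Proof of Lemma 5

Let
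$$Z=\{w\text{ a non-codeword}:\ |M_w\cap M|>n/4\},\qquad W=C\cup Z.$$
Then $z\in Z$. Let $\Gamma$ be the graph on $W$ joining words at distance 2. By (1), it is bipartite with parts $C$ and $Z$. In particular it has no triangles, so for each $p\in W$ the set
$$\Gamma_p=\{g:\ |g|=2,\ p+g\in W\}$$
is a matching. None of these objects depends on $u$.

**Step 1: regularity.** Let $p\notin W$ be an even word with $d(p,z)\le34$. At least $n/4-34$ pairs $g\in M_p\setminus M$ avoid $p+z$. For each of them, the event $g\subseteq u$ is a pattern. Each pair of $M$ lies in at most two of the supports, so $\Omega(n)$ of these patterns have disjoint supports.

If one of them occurs, then $p+g$ is a codeword two levels below $p$. A union bound over $p$ shows that, outside a negligible event,

> (∗) every word of level $r$ within distance 34 of $z$ that belongs to some code in $\mathcal C_r$ lies in $W$.

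Also, $r\ge1$ outside a negligible event.

Suppose both statements hold and $z$ is undecided. Let $b\in u$, and let $e\in M$ contain $b$. Any undecided level-$r$ neighbour of $z+\{b\}$ other than $z$ lies in $W$ and is at distance 2 from $z\in Z$. It therefore lies in $C$ and equals $z+e$. Conversely, $z+e$ has level $r$ and is undecided. So $z$ is regular.

**Step 2: the difference of two codes.** If $z$ is undecided, choose $C'\in\mathcal C_r$ containing $z$, and let $T$ be the set of level-$r$ words of $C\triangle C'$. Otherwise put $T=\varnothing$. Then
$$p\in T,\ b\in p+v\quad\Longrightarrow\quad p+\{a,b\}\in T\ \text{ for some }a\notin p+v. \tag{8}$$
Indeed, whichever of $C,C'$ omits $p$ contains another neighbour of $p+\{b\}$. That neighbour lies in $C\triangle C'$, so its level is $r$ and not $r-2$.

Call a word $p$ *$j$-flat* if there is $P\subseteq M$ with $|M\setminus P|\le L_j$ such that $p_I\in W$ for all $I\subseteq P$ with $|I|\le j$. Here
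$$L_0=0,\qquad L_j=A\,\ell\,(L_{j-1}+1)\quad(1\le j\le4),$$
where $A$ is a sufficiently large absolute integer constant. Flatness does not depend on $u$, and every $j$-flat word lies in $W$. Put $L=L_4=O(\ell^4)$ and $\rho_j=34-8j$.

**Claim.** For $0\le j\le4$, outside a negligible event, every $p\in T$ with $d(p,z)\le\rho_j$ is $j$-flat.

The Claim finishes the proof of the lemma. If $z$ is undecided and $e\in M$ meets $u$, then $z+e\in T$, so $z+e$ is 4-flat. Since $\Gamma$ is bipartite, the corresponding matching $P$ is a frame at $z+e$.

**Step 3: proof of the Claim.** The case $j=0$ follows from (∗). Let $j\ge1$, and let $\mathcal G$ be the event that the conclusion holds for $j-1$. Fix a word $p$ with $d(p,z)\le\rho_j$ that is not $j$-flat. There are only $n^{O(1)}$ such words, so it suffices to show that
$$\mathcal G\cap\{p\in T\}$$
has negligible probability. We may assume $p\in W$, since otherwise this event is empty.

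Let $M'$ consist of the pairs of $M$ that avoid $p+z$. Then $|M\setminus M'|\le34$, and $p+v$ agrees with $u$ on the pairs of $M'$.

An *obstruction* is an inclusion-minimal set $I\subseteq M'$ with $|I|\le j$ and $p_I\notin W$. Take a maximal family $\mathcal F$ of disjoint obstructions. The set $M'\setminus\bigcup\mathcal F$ contains no obstruction. As $p$ is not $j$-flat,
$$|\mathcal F|>(L_j-34)/4 .$$

For each $I\in\mathcal F$, fix a pair $f\in I$ and a coordinate $b\in f$, and put $J=I\setminus\{f\}$. By minimality, $p_J\in W$. If the matching $\Gamma_{p_J}$ covers $b$, let $\{a(I),b\}$ be its pair containing $b$, and put
$$w(I)=p_J+\{a(I),b\}.$$
Call $I$ *proper* if $a(I)$ exists and $w(I)$ is $(j-1)$-flat. These definitions do not involve $u$.

Call $I$ *active* if $b\in u$ and $u$ meets every pair of $J$. We show that
$$\text{on }\mathcal G\cap\{p\in T\},\text{ every active }I\text{ is proper and has }a(I)\notin p_J+v. \tag{9}$$

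All words in the following argument are within distance $\rho_{j-1}$ of $z$. So those in $T$ are $(j-1)$-flat, and in particular lie in $W$.

Suppose $J_0\subseteq J$, $p_{J_0}\in T$ and $g\in J\setminus J_0$. Apply (8) to $p_{J_0}$ and the coordinate in $g\cap u$. This gives a pair of $\Gamma_{p_{J_0}}$ that meets $g$ and leads to a word of $T$. By minimality of $I$, the pair $g$ also belongs to the matching $\Gamma_{p_{J_0}}$. The two pairs therefore coincide, and $p_{J_0}+g\in T$. By induction, $p_J\in T$. Applying (8) once more, to $p_J$ and $b$, gives (9).

If at least $\ell$ members of $\mathcal F$ are not proper, then one of them is active outside a negligible event, and (9) completes the argument. So assume that fewer than $\ell$ are not proper.

*Each coordinate equals $a(I)$ for at most $2L_{j-1}+1$ proper sets $I$.* Suppose that $t>2L_{j-1}+1$ proper sets have the same $a(I)$. Let $P(I)$ be a matching showing that $w(I)$ is $(j-1)$-flat. For another of these sets $I'$, write $J',b'$ for its associated data.

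The members of $\mathcal F$ are disjoint, so for each $I$ at most $L_{j-1}$ sets $I'$ have $J'\not\subseteq P(I)$. Since $\binom t2>tL_{j-1}$, there are $I\ne I'$ with $J'\subseteq P(I)$ and $J\subseteq P(I')$. The words $w(I)_{J'}$ and $w(I')_J$ are then both reached from $p$ by walks of length $|J|+|J'|+1$ in $\Gamma$. But they differ by the pair $\{b,b'\}$, so they are adjacent in $\Gamma$. This contradicts bipartiteness and proves the assertion.

Discard the non-proper sets, and also the at most $68(2L_{j-1}+1)$ proper sets with $a(I)\notin\bigcup M'$. For each remaining $I$, let $S(I)$ consist of $I$ together with the pair of $M$ containing $a(I)$. Then $|S(I)|\le5$, and each pair of $M$ lies in at most $4L_{j-1}+3$ of the sets $S(I)$. If $A$ is large enough, a greedy choice gives $\ell$ sets $I$ whose $S(I)$ are pairwise disjoint.

For each of these, the event
$$I\text{ is active and }a(I)\in p_J+v$$
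contains a pattern with support $S(I)$. To check this, note that $a(I)\notin f$, because $p_I\notin W$. If $a(I)$ lies in a pair of $J$, require $u$ to contain the other element of that pair. Otherwise require $a(I)\in u$. In both cases the requirement is compatible with $I$ being active.

Outside a negligible event, one of these $\ell$ patterns occurs. By (9), this excludes $\mathcal G\cap\{p\in T\}$. The Claim and Lemma 5 follow. ∎

### 5.2. Proof of Lemma 6

(a) We first bound the number of possible witnesses. Suppose $P$ is a witness for $z$, and let $J$ consist of three pairs of $P$ contained in $u$. For every $f\in P\setminus J$, the word $z_J+f$ has lower level than $z$, so it lies in $C$. Hence $z_J\notin C$ and $P\setminus J\subseteq M_{z_J}$.

Thus $P$ is specified by $J$ and by at most $L+3$ omitted pairs of $M_{z_J}$. So at most $n^{L+9}$ matchings are witnesses for at least one $u$ of positive probability. Fix such a matching $P$.

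Call $I\subseteq P$ *bad* if $|I|\in\{2,4\}$, $I$ is not closed, and $z_I\notin C$. We claim that there are $L\ell$ disjoint bad sets.

Otherwise, deleting fewer than $4L\ell$ pairs from $P$ leaves a matching $P'$ with no bad subset and with $|P'|\ge n/2-L'$. At least $\sqrt n$ pairs of $P$ lie outside $M$, since $u$ never contains a pair of $M$. So there is some $g\in P'\setminus M$. If there were a pair $f\in P'\cap M$, then $\{f,g\}$ would not be closed, and both $z+f$ and $z+f+g$ would be codewords. This is impossible, so $P'\cap M=\varnothing$. But then $z$ is a hole, contrary to assumption.

For a bad set $I$, the set $S=\bigcup I$ meets more than $|S|/2$ pairs of $M$, and at most eight. Prescribe that $u$ contains a chosen element of $S$ in each of these pairs. If this pattern occurs, then $z_I$ has lower level than $z$, so $P$ is not a witness.

Each pair of $M$ lies in the supports of at most two of the patterns arising from our disjoint bad sets. Hence $\Omega(L\ell)$ of them have disjoint supports. A union bound over $P$ gives
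$$\mathbb P_z(z\text{ is marked})\le n^{L+9}\exp(-\Omega(L\ell)),$$
which is negligible.

(b) At least $n/4-L-2$ pairs $g\in P\setminus M$ avoid $e$. Among the corresponding patterns $g\subseteq u$, there are $\Omega(n)$ with disjoint supports, each of probability $1/16$. By Chernoff's bound, at least $\sqrt n$ of them occur outside a negligible event. These pairs are then contained in $z+e+v$, so the frame $P$ is a witness for $z+e$. ∎

### 5.3. Proof of Lemma 7

For every hole $z$, fix a matching $P_z$ as in the definition. The minimal nonempty closed subsets of $P_z$ correspond to the cycles of $P_z\cup M_z$. They are disjoint, each has at least two pairs, and every closed subset of $P_z$ is a union of them. Therefore:

- each pair of $P_z$ lies in at most one closed 2-subset of $P_z$;
- each non-closed 2-subset of $P_z$ lies in at most one closed 4-subset of $P_z$.

Say that $z$ is *attached* to the codeword $z+e+f$ for each non-closed 2-subset $\{e,f\}\subseteq P_z$. Every hole is attached to $\Omega(n^2)$ codewords. It thus suffices to show that $O(nL'^2)$ holes are attached to any fixed codeword $c$.

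Let $z=c+e+f$ be attached to $c$. For a 2-subset $\{g,h\}\subseteq P_z$, we have $c+g+h=z_I$, where $I=\{e,f\}\triangle\{g,h\}$. This is a codeword unless $I$ is empty or closed. By the two observations above,
$$c+g+h\in C\quad\text{for all but at most four 2-subsets }\{g,h\}\subseteq P_z. \tag{10}$$
In particular,
$$|P_z\setminus M_{c+g}|\le4\quad\text{for every }g\in P_z. \tag{11}$$

Choose a maximal family of holes attached to $c$ such that no two of their matchings have a pair in common. It has at most $\binom n2/(n/2-L')=O(n)$ members. Fix a member $z$, and let $Y$ be the set of holes $z'$ attached to $c$ with $P_{z'}\cap P_z\ne\varnothing$. By maximality, it remains to prove that $|Y|=O(L'^2)$.

Let $z'\in Y$. Applying (11) to a common pair of $P_z$ and $P_{z'}$ gives
$$|P_z\cap P_{z'}|\ge n/2-2L'-8.$$
Applying (11) again, every $g\in P_{z'}$ satisfies
$$|M_{c+g}\cap P_z|\ge n/2-2L'-12>n/4.$$
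So $P_{z'}$ is contained in the matching $Q=Q(c,P_z)$ of (2), and $|Q\setminus P_{z'}|\le L'$.

Form a graph with vertex set $Q$. For each $z'=c+e'+f'\in Y$, where $e',f'\in P_{z'}$, put in the edge $\{e',f'\}$. Different holes give different edges.

Holes are not codewords. So (10), applied to any $z'\in Y$, shows that at most four edges of this graph lie inside $P_{z'}$. Both ends of the edge of $z'$ lie in $P_{z'}$, so they have degree at most $L'+4$. Thus the maximum degree of the graph is at most $L'+4$.

Finally, all but at most four edges meet $Q\setminus P_z$, a set of at most $L'$ vertices. Hence
$$|Y|\le4+L'(L'+4).$$
This proves Lemma 7 and completes the proof of Theorem 2. ∎

## 6. What remains open

Together, the two theorems give
$$(15-o(1))\,K(n)\le B(n-1)\le K(n)^{1+o(1)}.$$
We have not determined whether $B(n-1)/K(n)$ is bounded, or whether it tends to 15.
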